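\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{factdef}[thm]{Fact/Definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{setup}[thm]{Set Up}
\newtheorem{revision}[thm]{Revision}
\newtheorem{bonus}[thm]{Bonus}
\newtheorem{warning}[thm]{Warning}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathscr O}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rk}{rank}

\begin{document}

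\title{Flipping and algebraisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar has conjectured that a proper family of complex spaces over a disc is Moishezon, with fibres of general type, as soon as one component of its central fibre is of general type. We prove this whenever the central fibre is projective. That fibre may be reducible, non-reduced and arbitrarily singular, and no algebraic or K\"ahler hypothesis is made on the rest of the family. It follows that every formal deformation of a complex projective variety of general type, whatever its singularities, is algebraisable, so that such a variety has an algebraic versal deformation. The proof runs a minimal model programme on the total space, scaled by a line bundle which exists only on the central fibre.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Grothendieck algebraises a proper formal scheme by means of a line bundle, defined on all of it, which is ample on the closed fibre, \cite[5.4.5]{EGA}. McQuillan allows algebraic spaces and in exchange needs only a line sheaf on each component which is, in essence, nef and big, \cite[Theorem 1.4]{McQ}. On a variety of general type the bundle which is sure to deform is the canonical one, and it need not be nef. Bigness alone is not enough, since there are twistor spaces with big anticanonical bundle whose small deformations are not Moishezon, \cite{Cam}, \cite{LP}.

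The natural remedy is to pass to a minimal model. This has to be done for the family, however, and the minimal model programme is normally run on a space already known to be projective or K\"ahler. Koll\'ar got round the difficulty when the closed fibre is projective with canonical singularities, by deforming its programme one step at a time, \cite{Kol21a}. As he points out, semistable flips prevent this for worse singularities. He nevertheless proposed the following, where $\DD$ is a disc.

\begin{conj}[{\cite[Conjecture 4]{Kol22}}]\label{conj}
Let $f:X\to\DD$ be a proper map from a complex manifold. If some irreducible component of $X_0$ is of general type then, over a smaller disc, $f$ is Moishezon and all the other fibres are of general type.
\end{conj}

The recent progress on invariance of plurigenera does not reach this statement. It concerns smooth families, \cite{LPWZ}, \cite{HL}, \cite[Theorem 1.5]{FLR}, or families which are K\"ahler or bimeromorphic to K\"ahler ones, \cite{HLR}, \cite{CRWa}, \cite{CRWb}. Our main result settles the conjecture for every projective central fibre. We write $\vol(S)$ for the volume of the canonical bundle of a resolution of $S$.

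\begin{thm}\label{main}
Let $f:X\to\DD$ be a proper surjective map with connected fibres from a connected normal complex space. Suppose that the reduction of $X_0$ is projective, with irreducible components $S_1,\dots,S_r$, and that some $S_j$ is of general type. Then, over a smaller disc, $f$ is Moishezon and every $X_t$, $t\neq0$, is of general type, with
\begin{equation}\label{intro1}
\vol(X_t)\ \geq\ \sum_j\vol(S_j).
\end{equation}
\end{thm}

Combined with the growth criterion of \cite{McQ}, this removes both the line sheaf and the nefness from the algebraisation problem for varieties of general type.

\begin{thm}\label{two}
Let $X_0$ be a reduced projective $\CC$-scheme of pure dimension whose irreducible components are all of general type. Let $A$ be a complete Noetherian local $\CC$-algebra with residue field $\CC$. Then every proper flat formal scheme over $\Spf A$ with closed fibre $X_0$ is the completion of a proper algebraic space over $A$. In particular, $X_0$ has a formally versal deformation which is a proper flat algebraic space over a $\CC$-scheme of finite type.
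\end{thm}

One should not expect projectivity in these conclusions, since it is not an open condition once the singularities are worse than rational, \cite{Kol21b}. It is also important to say what is not proved.

\begin{rmk}\label{rmk:limits}
We do not prove Conjecture \ref{conj} in full. For non-projective $X_0$ we obtain it only in the two cases of Bonus \ref{bonus}. In particular we do not decide whether the small deformations of an arbitrary Moishezon manifold of general type are Moishezon. Nothing is claimed in positive or mixed characteristic.
\end{rmk}

The method is to run the programme on the total space of a semistable model, and to choose each step on its central fibre. An ample class $H$ on that fibre need not extend even to first order. It still singles out a contraction of the fibre, the contraction extends, and it can be flipped. The class $H$ can then be carried across the flip, because the combination of $H$ and $K$ which defines the contraction descends, while $K$ exists everywhere, \S\ref{S:flip}. Termination takes place on the strata of the central fibre, which are projective, \S\ref{S:term}. We never need to reach a minimal model. It is enough to make $K+\mu H$ ample for small $\mu$, and then to remove $H$ by a Morse inequality whose error is $O(\mu)$ uniformly in the model, \S\ref{S:count}.

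Several ingredients are borrowed. Extending a contraction from the central fibre by \cite[11.4]{KM92}, and then taking a relative canonical model, is the mechanism of \cite{Kol21a}. Semistable programmes over a disc are constructed in \cite{KNX} for projective families. For K\"ahler families they are constructed in \cite{CRWb}, where the contractions are likewise built on the central fibre. The argument of \S\ref{S:term} adapts Shokurov's special termination, as in \cite{Fuj07} and \cite[\S4]{BCHM}. What is added here is the scaling by a class which lives only on a reducible fibre, and the estimate which gets rid of it. The results we quote are stated in the Appendix.

\section{Scaled models in general}\label{S:models}

\begin{setup}\label{setup}
The coordinate on $\DD$ is $t$. A \emph{family} is a proper surjective map $f:X\to\DD$ with connected fibres, where $X$ is connected and normal of dimension $n+1\geq2$. Its central fibre $X_0$ is the divisor of $t$, with its scheme structure. Families are germs along $X_0$, so $\DD$ may be shrunk without comment. We write $\QQ$-line bundles additively, and usually omit pull-backs from the notation.
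\end{setup}

The objects on which the programme operates are the following.

\begin{defn}\label{def:model}
A \emph{scaled model} $(X,H,\lambda)$ consists of a family $X$, a class $H\in\Pic(X_0)\otimes\QQ$ and a rational number $\lambda>0$, such that:
\begin{enumerate}
\item[(a)] $X_0$ is reduced, $K=K_X$ is $\QQ$-Cartier, and $(X,X_0)$ is dlt, cf.\ \ref{A:dlt};
\item[(b)] $K+\mu H$ is ample on $X_0$ for all rational $\mu<\lambda$ close to $\lambda$;
\item[(c)] $X_0$ has a component of general type, and $H$ is big on each such component.
\end{enumerate}
We put $V(X)=\sum_S\vol(S)$, summed over the components of $X_0$.
\end{defn}

\begin{warning}
The class $H$ is defined on $X_0$ only, and need not be nef. Nor is $X$ supposed $\QQ$-factorial, projective over $\DD$, or K\"ahler.
\end{warning}

The hypothesis of the main theorem provides a starting point.

\begin{fact}\label{fact:start}
Let $X$ be as in Theorem \ref{main}. After a base change $t=s^d$ there is a scaled model $(X^0,H^0,\lambda_0)$ with the following properties. The space $X^0$ is smooth, its fibres over $s\neq0$ are resolutions of those of $X$, the class $H^0$ is ample, and $V(X^0)\geq\sum_j\vol(S_j)$.
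\end{fact}

\begin{proof}
Semistable reduction, \cite{KKMS}, \cite[7.17]{KM98}, gives a projective modification $X^0$ of a base change of $X$, which is smooth and has a reduced simple normal crossing central fibre. This fibre is projective over $(X_0)_{\rm red}$, so it is projective. Each $S_j$ is the image of one of its components under a generically finite map, and the volume of that component is at least $\vol(S_j)$. Take $H^0$ ample and $\lambda_0\gg0$.
\end{proof}

We next lower the coefficient of $H$ as far as nefness allows.

\begin{factdef}\label{fact:threshold}
Let $(X,H,\lambda)$ be a scaled model. Its \emph{threshold} $\lambda^+<\lambda$ is the least $\mu\geq0$ such that $K+\mu H$ is nef on $X_0$. The class $K+\mu H$ is ample for rational $\mu\in(\lambda^+,\lambda)$, and for rational $\mu\in[\lambda^+,\lambda)$,
\begin{equation}\label{model1}
(K+\mu H)^n\cdot S\ \geq\ \vol(S)\quad\text{for every component $S$ of $X_0$.}
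\end{equation}
If $\lambda^+>0$ then it is rational, and there is a map $c_0:X_0\to Z_0$ to a projective scheme, contracting at least one curve, such that
\begin{equation}\label{model2}
c_{0*}\OO_{X_0}=\OO_{Z_0},\qquad R^1c_{0*}\OO_{X_0}=0,\qquad K+\lambda^+H=c_0^*L,
\end{equation}
where $L$ is an ample $\QQ$-line bundle and $-K$ is $c_0$-ample.
\end{factdef}

\begin{proof}
Ampleness on $(\lambda^+,\lambda)$ follows from (b) by convexity. If $S$ is not of general type then \eqref{model1} follows from nefness. Otherwise $K|_S=K_S+\Theta_S$ with $\Theta_S\geq0$, so the pluricanonical forms of a resolution of $S$ give sections of multiples of $K|_S$. Since $H|_S$ is big, the volume of the nef class $(K+\mu H)|_S$ is at least $\vol(S)$.

Now fix a rational $\nu\in(\lambda^+,\lambda)$ and put $A=K+\nu H$. For $\mu<\nu$,
\begin{equation}\label{model3}
K+\mu H=\Big(1-\frac{\mu}{\nu}\Big)\Big(K+\frac{\mu}{\nu-\mu}\,A\Big).
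\end{equation}
By \ref{A:dlt}, $X_0$ is a projective semi log canonical scheme with canonical class $K|_{X_0}$. So, if $\lambda^+>0$, then \ref{A:slc}(1) shows that $\lambda^+$ is rational and that $K+\lambda^+H$ is semiample. It is not ample, by the minimality of $\lambda^+$. Let $c_0$ be the contraction it defines. By \eqref{model3}, $-K$ is a positive multiple of $A$ modulo $c_0^*L$, hence is $c_0$-ample. The vanishing in \eqref{model2} is then \ref{A:slc}(2).
\end{proof}

\section{The flip of a scaled model}\label{S:flip}

Throughout this section $(X,H,\lambda)$ is a scaled model with $\lambda^+>0$. Although $H$ does not leave the central fibre, the contraction does.

\begin{fact}\label{fact:contract}
The map $c_0$ is the central fibre of a projective bimeromorphic map of families $c:X\to Z$, for which $-K$ is relatively ample. Let $\Sigma\subset Z$ be the closed analytic set over which $c$ is not an isomorphism. Then $\Sigma$ meets $Z_0$, and no component of $X_0$ of general type is mapped into $\Sigma$.
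\end{fact}

\begin{proof}
By \eqref{model2} and \ref{A:extend}, $c_0$ extends to a map $c:X\to Z$, where $Z$ is a flat deformation of $Z_0$. Apply $c_*$ to
\[
0\to\OO_X\xrightarrow{\ t\ }\OO_X\to\OO_{X_0}\to0 .
\]
Nakayama's lemma gives $R^1c_*\OO_X=0$ near $Z_0$. So $\OO_Z\to c_*\OO_X$ is an isomorphism modulo $t$, and hence an isomorphism, since neither side has $t$-torsion. Thus $Z$ is normal and $c$ has connected fibres. Relative ampleness is an open condition on the target of a proper map, so $-K$ is $c$-ample near $Z_0$.

Let $S$ be a component of general type. By \eqref{model1}, $c_0$ is generically finite on $S$. A general point $x\in S$ is therefore isolated in its fibre, and by connectedness it is the whole fibre. So $c$ is an isomorphism near $x$, and in particular it is bimeromorphic. Finally $\Sigma$ meets $Z_0$ because $c_0$ contracts a curve.
\end{proof}

Since $c$ is projective, we can take its relative canonical model $c^+:X^+\to Z$, \ref{A:can}. We call this the flip, whether or not $c$ contracts divisors. Let $W$ be the normalised graph of $X\dashrightarrow X^+$, and put $K^+=K_{X^+}$. By \ref{A:can}, on $W$ we have
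\begin{equation}\label{flip1}
K=K^++E,\qquad E\geq0,\qquad \operatorname{Supp}E=\text{the preimage of }\Sigma .
\end{equation}

\begin{factdef}\label{fact:flip}
On $X_0^+$ define
\begin{equation}\label{flip2}
H^+=\frac1{\lambda^+}\big((c_0^+)^*L-K^+\big).
\end{equation}
Then $(X^+,H^+,\lambda^+)$ is a scaled model, the \emph{flip} of $(X,H,\lambda)$. Moreover:
\begin{enumerate}
\item[(1)] $V(X^+)=V(X)$;
\item[(2)] the strata of $X_0^+$ are the transforms of those strata of $X_0$ which are not mapped into $\Sigma$;
\item[(3)] on the central fibre $W_0$ we have $H^+=H+E/\lambda^+$, and so, for rational $\mu$,
\begin{equation}\label{flip3}
K+\mu H=(K^++\mu H^+)+\Big(1-\frac{\mu}{\lambda^+}\Big)E .
\end{equation}
\end{enumerate}
\end{factdef}

\begin{proof}
The map $X\dashrightarrow X^+$ extracts no divisor, so $X_0^+$ is generically reduced. Being a Cartier divisor in a normal space, it is reduced. Both central fibres are pulled back from $Z$. Hence, by \eqref{flip1}, log discrepancies for $(X^+,X_0^+)$ are at least those for $(X,X_0)$, and they are strictly larger exactly when the centre in $Z$ lies in $\Sigma$. Off $\Sigma$ the two pairs are isomorphic. So $(X^+,X_0^+)$ is dlt, and (2) holds. Item (1) follows from the last assertion of Fact \ref{fact:contract}.

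On $W_0$ both $K+\lambda^+H$ and $K^++\lambda^+H^+$ are the pull-back of $L$. Together with \eqref{flip1} this gives (3). The transform in $W$ of a component of general type does not lie in $\operatorname{Supp}E$, so by (3) the class $H^+$ is big on it. This is condition (c). Lastly,
\[
K^++\mu H^+=\frac{\mu}{\lambda^+}(c_0^+)^*L+\Big(1-\frac{\mu}{\lambda^+}\Big)K^+ .
\]
Since $L$ is ample and $K^+$ is $c^+$-ample, this is ample for $\mu$ slightly less than $\lambda^+$, which is condition (b).
\end{proof}

We may therefore iterate.

\begin{setup}\label{setup:seq}
Start from the model of Fact \ref{fact:start}. Let $\lambda_{i+1}$ be the threshold of $(X^i,H^i,\lambda_i)$. If $\lambda_{i+1}=0$ we stop, and otherwise $(X^{i+1},H^{i+1},\lambda_{i+1})$ is the flip. We write $K^i$, $c_i$, $Z^i$, $\Sigma_i$ and $E_i$ for the data attached to $X^i$. By \eqref{flip3}, for $k\leq i$ we have, on the central fibre of any family dominating $X^k,\dots,X^i$,
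\begin{equation}\label{flip4}
K^k+\mu H^k=(K^i+\mu H^i)+\sum_{k\leq j<i}\Big(1-\frac{\mu}{\lambda_{j+1}}\Big)E_j .
\end{equation}
The coefficients in the sum are positive when $\mu<\lambda_i$.
\end{setup}

\section{Termination}\label{S:term}

The disc may shrink at every step, but this is harmless, as the following argument uses only the central fibres.

\begin{fact}\label{fact:term}
Either the sequence of Set Up \ref{setup:seq} stops, or $\lambda_i\to0$.
\end{fact}

\begin{proof}
Suppose that the sequence is infinite and that $\lambda_i\geq\varepsilon>0$ for all $i$. By \ref{fact:flip}(2) the number of strata never increases. After discarding finitely many steps we may assume that no stratum is ever mapped into $\Sigma_i$. Each stratum $T$ then has birational transforms $T^i\subset X^i_0$ for all $i$. Every $\Sigma_i$ meets the image of some component of $X_0^i$, and the components are strata. So the following gives a contradiction.

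\begin{claim}\label{claim:term}
For every stratum $T$, we have $c_i(T^i)\cap\Sigma_i=\emptyset$ for $i\gg0$.
\end{claim}

We prove the claim by induction on $\dim T$. For points it has just been arranged. In general, \ref{A:dlt} gives projective dlt pairs $(T^i,\Theta^i)$ with
\[
K_{T^i}+\Theta^i=K^i|_{T^i},
\]
such that $\lfloor\Theta^i\rfloor$ is the union of the smaller strata in $T^i$. By induction there is an $i_0$ such that, for $i\geq i_0$, the map $T^i\dashrightarrow T^{i+1}$ is an isomorphism from a neighbourhood of $\lfloor\Theta^i\rfloor$ to a neighbourhood of $\lfloor\Theta^{i+1}\rfloor$, and $c_i(\lfloor\Theta^i\rfloor)$ misses $\Sigma_i$.

For a divisorial valuation $v$ of $\CC(T)$, let $a_i(v)$ be its log discrepancy for $(T^i,\Theta^i)$. Say that $v$ is \emph{moved at $i$} if its centre in $Z^i$ lies in $\Sigma_i$. Restricting \eqref{flip1} to the transform of $T$ gives
\begin{equation}\label{term1}
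a_{i+1}(v)-a_i(v)=v(E_i|_T)\geq0,
\end{equation}
and the inequality is strict exactly when $v$ is moved at $i$. If $c_i(T^i)$ meets $\Sigma_i$, then some $v$ is moved at $i$. It is therefore enough to show that the functions $a_i$ are eventually independent of $i$.

\smallskip
\emph{Step 1: for $i\gg0$ no prime divisor of $T^{i+1}$ is moved at $i$.}
Suppose that $i\geq i_0$, and that $v$ is a prime divisor of $T^{i+1}$ which is moved at $i$. The centre of $v$ on $T^{i_0}$ is not contained in $\lfloor\Theta^{i_0}\rfloor$, for otherwise it would stay in $\lfloor\Theta^j\rfloor$ for all $j\geq i_0$ and $v$ would never be moved. In particular $a_{i_0}(v)>0$. The coefficients of $\Theta^{i+1}$ are standard, so for some integer $m\geq1$,
\begin{equation}\label{term2}
0<a_{i_0}(v)\leq a_i(v)<a_{i+1}(v)=\frac1m\leq1 .
\end{equation}
Off $\lfloor\Theta^{i_0}\rfloor$ the pair $(T^{i_0},\Theta^{i_0})$ is klt, so only finitely many valuations centred there have log discrepancy less than $1$, \cite[2.36]{KM98}. For each of them \eqref{term2} can happen only finitely often, since $a_i(v)$ is non-decreasing and only finitely many numbers $1/m$ exceed $a_{i_0}(v)$. This proves Step 1, say for $i\geq k$.

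\smallskip
\emph{Step 2: only finitely many models $T^i$ occur.}
By Step 1, for $i\geq k$ the map $T^k\dashrightarrow T^i$ extracts no divisor, and $\Theta^i$ is the push-forward of $\Theta^k$. Moreover no prime divisor of $T^i$ is moved at any $j$ with $k\leq j<i$. So the divisors $E_j|_T$ for these $j$ are exceptional over $T^i$.

Take $i>k$ and a rational $\mu\in(\lambda_{i+1},\lambda_i)$. Then $(K^i+\mu H^i)|_{T^i}$ is ample, and \eqref{flip4} shows that $T^i$ is the ample model of $(K^k+\mu H^k)|_{T^k}$. Fix a rational $\nu\in(\lambda_{k+1},\lambda_k)$, and let $A$ be the ample class $(K^k+\nu H^k)|_{T^k}$. By \eqref{model3}, $T^i$ is the ample model of
\begin{equation}\label{term3}
K_{T^k}+\Theta^k+\frac{\mu}{\nu-\mu}\,A .
\end{equation}
Since $\varepsilon\leq\mu\leq\lambda_{k+1}<\nu$, the coefficient of $A$ stays in a compact subset of $(0,\infty)$. By \ref{A:finite}, only finitely many birational maps $T^k\dashrightarrow T^i$ occur, up to isomorphism of the target.

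\smallskip
The function $a_i$ is determined by this map, because $\Theta^i$ is the push-forward of $\Theta^k$. So the sequence of functions $a_i$ takes finitely many values. It is non-decreasing by \eqref{term1}, and is therefore eventually constant. This proves the claim, and with it Fact \ref{fact:term}.
\end{proof}

\section{Counting sections}\label{S:count}

We now have models on which $K+\mu H$ is ample for arbitrarily small $\mu$. The sections which matter are those of $K$, and the cost of passing from one to the other can be bounded on the initial model. Write $f^0:X^0\to\DD$ for that model, and fix a rational number $C$ such that
\begin{equation}\label{count1}
CH^0-(K^0+\mu H^0)\ \text{ is nef on $X_0^0$ for all } 0\leq\mu\leq\lambda_0 .
\end{equation}
This is possible because $H^0$ is ample.

\begin{fact}\label{fact:count}
If $\mu\in(\lambda_{i+1},\lambda_i)$ is rational, then
\begin{equation}\label{count2}
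\limsup_{m\to\infty}\frac{n!}{m^n}\rk f^0_*\omega_{X^0}^{\otimes m}\ \geq\ V(X^0)-n\mu\,C^{n-1}(H^0)^n .
\end{equation}
\end{fact}

\begin{proof}
The graph of each flip is projective over its source. So there is a smooth family $g:W\to\DD$, in the sense that $W$ is a manifold, which is a projective modification of $X^0$, dominates $X^1,\dots,X^i$, and whose central fibre has simple normal crossing support. The scheme $W_0$ is projective, and all intersection numbers below are computed on it, with multiplicities. Put
\[
P=K^i+\mu H^i,\qquad H=H^0,\qquad F=\sum_{j<i}\Big(1-\frac{\mu}{\lambda_{j+1}}\Big)E_j,\qquad M=K^0-F .
\]
Here $P$ and $H$ are nef classes on $W_0$. By contrast the effective divisor $F$, and hence the $\QQ$-line bundle $M$, are defined on the whole of $W$. By \eqref{flip4},
\begin{equation}\label{count3}
M|_{W_0}=P-\mu H .
\end{equation}

By \eqref{model1} and \ref{fact:flip}(1) we have $P^n\geq V(X^0)$. On the other hand, by \eqref{count1}, the class $CH-P$ is the sum of a nef class and $F|_{W_0}$. Lemma \ref{A:eff} therefore gives
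\[
P^{a+1}\cdot H^{n-a-1}\leq C\,P^a\cdot H^{n-a},\qquad 0\leq a<n,
\]
whence
\begin{equation}\label{count4}
P^{n-1}\cdot H\ \leq\ C^{n-1}H^n .
\end{equation}
The number $H^n$ is the same on $W_0$ as on $X_0^0$, by the projection formula.

For a line bundle $N$ on $W$ put $R^q=(R^qg_*N)_0$. Then $R^0$ is free, and there are exact sequences
\[
0\to R^0/t\to H^0(W_0,N)\to\ker(t|R^1)\to0,\qquad 0\to R^1/t\to H^1(W_0,N).
\]
Since $\dim\ker(t|R^1)\leq\dim R^1/t$, we obtain
\begin{equation}\label{count5}
\rk g_*N\ \geq\ h^0(W_0,N)-h^1(W_0,N).
\end{equation}
Apply this to $N=mM$, with $m$ large and divisible. By \eqref{count3} and Lemma \ref{A:morse},
\[
\limsup_{m\to\infty}\frac{n!}{m^n}\rk g_*(mM)\ \geq\ P^n-n\mu\,P^{n-1}\cdot H .
\]
As $F\geq0$, the sheaf $g_*(mM)$ is contained in $f^0_*\omega_{X^0}^{\otimes m}$ near the origin. With \eqref{count4} this proves \eqref{count2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
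By Fact \ref{fact:term}, the estimate \eqref{count2} is available for arbitrarily small $\mu$. Its left hand side does not depend on $\mu$, nor on any shrinking of the disc, so it is at least $V(X^0)$. By semicontinuity $h^0(X^0_s,mK)$ is at least the rank of $f^0_*\omega_{X^0}^{\otimes m}$ for every $s\neq0$ in the original disc of Fact \ref{fact:start}. That fact now gives \eqref{intro1}, and so every $X_t$, $t\neq0$, is of general type.

Let $h:Y\to\DD$ be a resolution of $X$. Choose $t\neq0$ outside the countable set where some $h_*\omega_Y^{\otimes m}$ fails to commute with base change. For suitable $m$ the system $|mK_{Y_t}|$ is birational, so the meromorphic map $Y\dashrightarrow\mathbb P(h_*\omega_Y^{\otimes m})$ is generically finite onto its image. The Stein factorisation of its graph is bimeromorphic to $X$ and projective over a smaller disc. Hence $f$ is Moishezon.
\end{proof}

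Projectivity of $X_0$ was used only to find one class $H$ on all of its components at once. In two situations we can do without it. The first is a standard application of Hodge theory, in the manner of \cite{DJ}, and the second is a consequence of the theorem.

\begin{bonus}\label{bonus}
Let $f:X\to\DD$ be a family. Then $f$ is Moishezon near $0$, and its nearby fibres are of general type, in each of the following cases.
\begin{enumerate}
\item[(1)] Every component of $X_0$ is in Fujiki's class $\mathscr C$, and one of them has a resolution whose canonical map is generically finite.
\item[(2)] $X_0$ is a normal variety of general type, and there is a bimeromorphic morphism $c_0:X_0\to Z_0$ onto a normal projective variety with $R^1c_{0*}\OO_{X_0}=0$. For example, $X_0$ may be any resolution, projective or not, of a projective variety of general type with rational singularities.
\end{enumerate}
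\end{bonus}

\begin{proof}
The hypothesis of (1) survives semistable reduction, so suppose $X$ smooth and $X_0$ a reduced simple normal crossing divisor. Its strata are in class $\mathscr C$, so they have Hodge decompositions. Thus $H^q(X_0,\CC)$ has a mixed Hodge structure with ${\rm Gr}_F^0=H^q(X_0,\OO)$, and in particular it maps onto the latter group. This map factors through $(R^qf_*\OO_X)_0$. So all the $R^qf_*\OO_X$ are free near $0$, and $h^n(X_t,\OO)$ is constant. By duality $h^0(X_t,\omega_{X_t})$ is constant, so every section of $\omega_{X_0}$ extends.

The canonical forms of the given component $S$ are sections of $\omega_{X_0}$, after extension by zero. Choose $n+1$ of them whose ratios are local coordinates at a general point of $S$. The ratios of their extensions are then local coordinates on the nearby fibres, which are therefore of general type. We conclude as in the proof of Theorem \ref{main}.

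In case (2), the proof of Fact \ref{fact:contract} extends $c_0$ to a bimeromorphic map of families $X\to Z$, and Theorem \ref{main} applies to $Z$.
\end{proof}

\section{Algebraisation of formal deformations}\label{S:alg}

The passage from discs to formal bases rests on the following criterion, which we need only over complete local rings. These are excellent, so the consistency hypothesis of the reference is satisfied.

\begin{revision}[{\cite[6.3]{McQ}}]\label{rev:crit}
Let $R$ be a complete Noetherian local ring, and $\pi:\mathfrak X\to\Spf R$ a proper formal algebraic space. Suppose that every reduced irreducible component $\mathfrak X_i$, of relative dimension $d_i$ over its image, carries a coherent sheaf $\mathscr L_i$ of generic rank one such that the generic rank $r_i(k)$ of $\pi_*\mathscr L_i^{\otimes k}$ satisfies
\begin{equation}\label{alg1}
\liminf_{k\to\infty}k^{-d_i}r_i(k)>0 .
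\end{equation}
Then $\mathfrak X$ is the completion of a proper algebraic space over $R$.
\end{revision}

We shall check this for a single formal deformation.

\begin{setup}\label{setup:alg}
Let $X_0$ be as in Theorem \ref{two}, of dimension $n$. Let $f:\mathcal X\to(B,0)$ be a versal analytic deformation of $X_0$, \cite{Dou}, \cite{Gra}, regarded as a germ along $X_0$. Its completion $\mathfrak X$, over $R=\widehat\OO_{B,0}$, is formally versal. Every formal deformation of $X_0$ is thus a pull-back of $\mathfrak X$.
\end{setup}

\begin{fact}\label{fact:general}
Let $B'\subset B$ be an irreducible analytic germ at $0$, and let countably many proper analytic subsets of a representative of $B'$ be given. Then there is a point $b\in B'$, lying in none of them, such that every irreducible component of $\mathcal X_b$ has dimension $n$ and is of general type.
\end{fact}

\begin{proof}
If $B'$ is a point there is nothing to prove. Otherwise, take a point above $0$ in a resolution of $B'$, and a very general line through it in local coordinates. This gives a map $(\DD,0)\to(B',0)$ whose image lies in none of the given subsets. The preimage of their union is then countable.

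Let $Y$ be a reduced irreducible component of the germ of $\mathcal X\times_B\DD$ along $X_0$. By flatness $Y$ dominates $\DD$, and the components of $Y\cap X_0$ are associated subvarieties of $X_0$. Since $X_0$ is reduced and pure, they are irreducible components of $X_0$, and $\dim Y=n+1$. The normalisation of $Y$ is a family over the base of its Stein factorisation. Its reduced central fibre is finite over $X_0$, so it is projective and its components are of general type. Theorem \ref{main} now shows that all components of $Y_t$ are of general type for small $t\neq0$. There are finitely many $Y$, so all but countably many small $t$ give a suitable point $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By Set Up \ref{setup:alg} it is enough to algebraise $\mathfrak X$. Analytic local rings are excellent, so completion commutes with reduction and with normalisation. The reduced irreducible components of $\mathfrak X$ are therefore the completions of those of the germ $\mathcal X$.

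Let $\mathcal X'$ be one of the latter, with image $B'$. Let $\rho:\mathcal Y\to\mathcal X'$ be a resolution, and put $g=f\rho$. For $b\in B'$ outside a countable union of proper analytic subsets, the following hold:
\begin{enumerate}
\item[(i)] $\mathcal X'_b$ is a union of irreducible components of $\mathcal X_b$;
\item[(ii)] $B'$ is smooth at $b$, $g$ is smooth over $b$, and $\mathcal Y_b$ is a resolution of $\mathcal X'_b$;
\item[(iii)] every $g_*\omega_{\mathcal Y}^{\otimes m}$ is locally free and commutes with base change at $b$.
\end{enumerate}
By Fact \ref{fact:general} we can choose such a $b$ for which $\mathcal Y_b$ has pure dimension $n$, with components of general type. Fix $m$ such that $|mK_{\mathcal Y_b}|$ is birational on one of them, and put $\mathscr L=\rho_*\omega_{\mathcal Y}^{\otimes m}$. This is a coherent sheaf of generic rank one on $\mathcal X'$. Multiplication of sections factors as
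\begin{equation}\label{alg2}
{\rm Sym}^k\big(g_*\omega_{\mathcal Y}^{\otimes m}\big)\longrightarrow f_*\mathscr L^{\otimes k}\longrightarrow g_*\omega_{\mathcal Y}^{\otimes mk}.
\end{equation}
At $b$ the composite has rank at least $\delta k^n$, for some $\delta>0$ independent of $k$. The generic rank of the middle term is therefore at least $\delta k^n$ as well. By the theorem on formal functions this rank is unchanged by completion. So \eqref{alg1} holds with $d_i=n$, and $\mathfrak X$ is algebraisable by Revision \ref{rev:crit}.

Its algebraisation is proper and formally flat, hence flat. It is thus an effective formally versal deformation of $X_0$, and Artin's algebraisation theorem, \cite[Theorem 1.6]{Art69}, gives the last assertion.
\end{proof}

\begin{rmk}
The same proof, with Bonus \ref{bonus} in place of Theorem \ref{main}, applies to two further classes of proper algebraic spaces $X_0$. The first consists of those which are reduced and pure, with a generically finite canonical map on a resolution of every component. The second consists of those in \ref{bonus}(2). Here one uses that compact Moishezon spaces are algebraic spaces, \cite[Theorem 7.3]{Art70}.
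\end{rmk}

\appendix
\section{Appendix}\label{S:A}

\subsection{Singularities of the central fibre}

\begin{revision}\label{A:dlt}
Let $X$ be a family with $X_0$ reduced and $K_X$ $\QQ$-Cartier. The pair $(X,X_0)$ is \emph{dlt} if it has simple normal crossings off a closed analytic set, and every divisor over $X$ with centre in that set has positive log discrepancy. A \emph{stratum} is an irreducible component of an intersection of components of $X_0$. We use the following standard facts, \cite[Chapter 5]{KM98}, \cite[3.45, 4.16, 4.19]{Kol13}; see \cite{Fuj22} for the analytic category.
\begin{enumerate}
\item[(1)] $X$ is klt and Cohen--Macaulay, and the strata are exactly the log canonical centres of $(X,X_0)$.
\item[(2)] Each stratum $T$ is normal, and adjunction gives a dlt pair $(T,\Theta_T)$ with $K_X|_T=K_T+\Theta_T$. The coefficients of $\Theta_T$ are $1$ or of the form $1-1/m$, and $\lfloor\Theta_T\rfloor$ is the union of the strata properly contained in $T$.
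\item[(3)] $X_0$ is semi log canonical, with $K_{X_0}=K_X|_{X_0}$.
\end{enumerate}
No different appears in (3). Indeed $X_0$ is Cartier, so at its codimension one points $X$ is smooth.
\end{revision}

\begin{revision}\label{A:slc}
Let $Y$ be a projective semi log canonical scheme. The cone, base point free and vanishing theorems of \cite[\S1]{Fuj14} give the following.
\begin{enumerate}
\item[(1)] If $A$ is an ample $\QQ$-line bundle, and the least $a\geq0$ for which $K_Y+aA$ is nef is positive, then $a$ is rational and $K_Y+aA$ is semiample.
\item[(2)] If $c:Y\to Z$ is a map of projective schemes and $-K_Y$ is $c$-ample, then $R^qc_*\OO_Y=0$ for $q>0$.
\end{enumerate}
\end{revision}

\subsection{Contractions and canonical models}

\begin{revision}[{\cite[11.4]{KM92}}]\label{A:extend}
Let $c_0:X_0\to Z_0$ be a map of compact complex spaces with $c_{0*}\OO_{X_0}=\OO_{Z_0}$ and $R^1c_{0*}\OO_{X_0}=0$. Let $X\to\DD$ be a proper flat deformation of $X_0$. Then, over a smaller disc, $c_0$ extends to a map from $X$ to a proper flat deformation of $Z_0$.
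\end{revision}

Normality plays no part in this. The direct images of the structure sheaves of the thickenings of $X_0$ define a formal extension of $c_0$. This is a formal section, over $\DD$, of the Douady space of maps from the fibres of $X$ to those of a versal deformation of $Z_0$. Artin approximation replaces it by a convergent section through the same point.

\begin{revision}\label{A:can}
Let $c:X\to Z$ be a projective bimeromorphic map of normal complex spaces, with $X$ klt and $-K_X$ relatively ample. The algebra $\bigoplus_mc_*\omega_X^{[m]}$ is locally finitely generated, \cite[Theorem 1.18]{Fuj22}, \cite[Theorem 1.3]{DHP}. Near a compact subset of $Z$, its Proj is a normal space $X^+$, projective and bimeromorphic over $Z$, on which $K_{X^+}$ is $\QQ$-Cartier and relatively ample. The map $X\dashrightarrow X^+$ extracts no divisor, and it is an isomorphism wherever $c$ is.

On the normalised graph, $E=K_X-K_{X^+}$ is anti-ample over $Z$. By the negativity lemma it is effective, and its support is the whole preimage of the set over which $c$ is not an isomorphism, \cite[3.38, 3.39]{KM98}.
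\end{revision}

\begin{revision}\label{A:finite}
Let $(T,\Theta)$ be a projective dlt pair with rational coefficients, $A$ an ample $\QQ$-divisor, and $I\subset(0,\infty)$ a compact interval. Then the divisors $K_T+\Theta+aA$, $a\in I$, have only finitely many ample models. This is \cite[Corollary 1.1.5]{BCHM}, once a small multiple of $A$ has been used to make the pair klt, \cite[2.43]{KM98}.
\end{revision}

\subsection{Intersection numbers on the central fibre}

The first lemma is the algebraic Morse inequality of Siu and Demailly, cf.\ \cite[2.2.15]{Laz}. We include the proof because we need it on a non-reduced scheme.

\begin{lem}\label{A:morse}
Let $P$ and $Q$ be nef $\QQ$-line bundles on a projective scheme $Y$ of dimension $n\geq1$, and let $\varepsilon>0$. For all sufficiently large and divisible $m$,
\[
h^0\big(m(P-Q)\big)-h^1\big(m(P-Q)\big)\ \geq\ \big(P^n-nP^{n-1}\cdot Q-\varepsilon\big)\frac{m^n}{n!}.
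\]
\end{lem}

\begin{proof}
After adding the same small ample class to $P$ and $Q$, and rescaling, we may suppose that both are very ample line bundles. Choose $G\in|Q|$ containing no associated point of $Y$. Multiplication by a general section of $Q$ is injective on $G$, so $h^0(G,mP-jQ)\leq h^0(G,mP)$ for $j\geq0$. Write $\chi_1=h^0-h^1$. The restriction sequence to $G$ gives
\[
\chi_1\big(mP-(j+1)Q\big)\ \geq\ \chi_1(mP-jQ)-h^0(G,mP).
\]
Summing over $0\leq j<m$ yields $\chi_1(m(P-Q))\geq\chi_1(mP)-m\,h^0(G,mP)$. Serre vanishing and Riemann--Roch finish the proof.
\end{proof}

\begin{lem}\label{A:eff}
Let $W$ be a family whose total space is smooth, and whose central fibre $W_0=\sum m_kW_k$ is projective with simple normal crossing support. Let $F$ be an effective $\QQ$-divisor on $W$, and $\alpha$ a product of $n-1$ nef classes on $W_0$. Then $F\cdot\alpha\geq0$ on $W_0$.
\end{lem}

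\begin{proof}
We may suppose that $F$ is prime. If it is not a component of $W_0$, then it restricts to an effective divisor on each $W_k$, and the assertion is clear. If $F=W_j$, then
\[
\sum_km_k\big(\OO(W_j)\cdot\alpha\big)_{W_k}=\sum_km_k\big(\OO(W_k)\cdot\alpha\big)_{W_j}=\big(\OO(W_0)\cdot\alpha\big)_{W_j}=0 .
\]
Indeed, for $k\neq j$ the terms on both sides are $m_k$ times the degree of $\alpha$ on $W_j\cap W_k$, and $\OO(W_0)$ is trivial. Note that this does not require $\alpha$ to extend beyond $W_0$.
\end{proof}

\end{document}
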